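# Birational maps of threefolds with dynamical degree one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the degrees of the iterates of a birational self-map of a complex projective threefold either grow exponentially or are bounded by a polynomial. In the second case, if the threefold is uniruled, the map preserves a fibration. Both statements apply to every Cremona transformation of $\mathbb P^3$.

## Introduction

Let $X$ be a complex projective threefold, $H$ an ample divisor and $f\in\mathrm{Bir}(X)$. Put $\deg f=f^*H\cdot H^2$ and $\lambda_1(f)=\lim(\deg f^n)^{1/n}$. We say that $f$ *preserves a fibration* if it preserves a subfield of $\mathbb C(X)$ of transcendence degree 1 or 2 over $\mathbb C$. Otherwise $f$ is *primitive*.

On a surface, a map with $\lambda_1=1$ has bounded, linear or quadratic degree growth, and in the last two cases it preserves a fibration. This is due to Gizatullin, Cantat and Diller–Favre [Gi, Ca, DF]. Urech [Ur, Questions 1 and 4] records the two corresponding problems in higher dimension:

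1. Can $\deg f^n$ have intermediate growth, such as $e^{\sqrt n}$?
2. Does a map of polynomial growth preserve a fibration?

For automorphisms of threefolds, Lo Bianco [LB] determined the possible growth rates and asked the second question. For pseudo-automorphisms the first question is linear algebra, and it is also settled for special groups such as that of [Da]. For arbitrary birational maps, Cantat and Xie [CX] showed that unbounded degrees cannot grow arbitrarily slowly. No general reduction to linear algebra exists, since $\lambda_1$ can be transcendental on $\mathbb P^3$ [BDJK]. To my knowledge, both questions were open for $\mathrm{Bir}(\mathbb P^3)$.

**Theorem A.** *If $X$ is a uniruled complex projective threefold and $\lambda_1(f)=1$, then $f$ preserves a fibration.*

**Theorem B.** *If $X$ is any complex projective threefold and $\lambda_1(f)=1$, then $\deg f^n$ is bounded by a polynomial in $n$.*

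Theorem B settles the first question in dimension three over $\mathbb C$. Theorem A needs some hypothesis on $X$, as translations of simple abelian threefolds show. We do not settle the second question for Calabi–Yau threefolds.

**Method.** Part of our argument resembles the strategy that Cantat, Paris-Romaskevich and Xie [CPX] use to classify free actions on threefolds. They first extract invariant objects from pluricanonical forms and the Albanese map. When this gives nothing, they apply an index formula to all iterates and combine it with Hodge-theoretic positivity and unipotence.

Section 5 uses similar ingredients, with $-K$ in place of $K$ and Riemann–Roch in place of the Lefschetz formula. It requires a model on which $f$ acts linearly on divisor classes. Sections 2–4 construct one, using almost invariant polarizations and Birkar's boundedness theorems.

## 1. Models and polarizations

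We freely use the log minimal model program (MMP) and log abundance for threefolds [KM, Sh, KMM], and [BCHM] for big real boundaries. The growth type of $\deg f^n$ is a birational invariant. If $\lambda_1(f)=1$, the same holds for $f^{-1}$ and for the map induced on the base of an invariant fibration [DS, DN].

Until Section 6, $X$ is rationally connected. In particular, numerical and $\mathbb R$-linear equivalence agree.

A *model* is a projective $\mathbb Q$-factorial terminal variety $Y$ with function field $\mathbb C(X)$. For a prime divisor $v$ over $X$, let $A_Y(v)$ be its log discrepancy. It equals 1 exactly when $v$ is a divisor on $Y$.

Two models are *$K$-equivalent* if $A_Y=A_{Y'}$. The map $f$ is *crepant on $Y$* if it preserves $A_Y$. It is then a pseudo-automorphism of $Y$, that is, an isomorphism in codimension one.

We need the following well-known fact.

**(T)** *Over a terminal threefold point of index $r\ge5$ there are divisors of log discrepancy $1+j/r$ for all $0<j<r$.*

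Indeed, the point is $\{xy+h(z^r,t)=0\}/\mu_r(b,-b,1,0)$ by the classification in [Re]. Blow up with weights $(p/r,\,m-p/r,\,j/r,\,1)$, where $0<p<r$, $p\equiv jb \pmod r$, and $m$ is the weighted order of $h$.

A *polarization* is a big divisor $L$ on a smooth model $W$ that is a positive real combination of base-point-free divisors. We identify divisors on smooth models with their pull-backs, and write $L\le M$ if $M-L$ is pseudo-effective.

Let $Y$ be projective, $\mathbb Q$-factorial and birational to $X$, and take $p:W\to Y$ to be a morphism. Put $L_Y=p_*L$ and
$$m_Y(L)(v)=v(p^*L_Y-L)\ge0,\qquad a_{Y,L}=A_Y-m_Y(L).$$
A model $Y$ is *$L$-minimal* if $K_Y+L_Y$ is nef and $a_{Y,L}\ge1$. Then $K_Y+L_Y$ is semiample. If $K_W+L$ is pseudo-effective, the MMP from $W$ gives an $L$-minimal model which is *strict*, meaning that $a_{Y,L}(v)>1$ for all exceptional $v$.

In that case put
$$\beta_L(v)=A_W(v)+\inf\{v(\Delta):0\le\Delta\sim_{\mathbb R}K_W+L\}.$$
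This is independent of $W$, and $\beta_{tL}$ is non-increasing in $t$. Pushing $\Delta$ forward to $Y$ and pulling it back shows that
$$a_{Y,L}\le\beta_L,\quad\text{with equality if $Y$ is $L$-minimal.}\tag{1}$$
It follows that
$$\text{if $Y$ is $tL$-minimal for all $t$ near $s$ and $Y'$ is $sL$-minimal, then }A_Y=A_{Y'}.\tag{2}$$
Indeed, $a_{Y',tL}-a_{Y,tL}$ is affine in $t$, is non-positive near $s$, and vanishes at $s$.

We say that $M$ is *$\delta$-close* to $L$ if $(1-\delta)L\le M\le(1+\delta)L$. We say that $L$ is *$\delta$-invariant* if $f^*L$ is $\delta$-close to $L$.

**Lemma 1.** *If $\lambda_1(f)=1$, then for every $\delta>0$ some polarization $L=\sum_{|i|\le N}q^{|i|}f^{i*}H$ is $\delta$-invariant. Rational connectedness is not needed here.*

*Proof.* For $0<q<1$ we have $(f^{\pm1})^*L\le q^{-1}L+q^N(f^{\pm(N+1)})^*H$. Siu's inequality [La, Theorem 2.2.15] gives $f^{j*}H\le(3\deg f^j/H^3)\,H$, and $H\le L$. Take $q$ close to 1 and then $N$ large. This gives $(f^{\pm1})^*L\le(1+\delta)L$. ∎

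**Lemma 2.** *If $f$ is a pseudo-automorphism of $Y$, $f^*G\sim G$ and $h^0(G)\ge2$, then $f$ preserves a fibration.*

*Proof.* The linear action on $H^0(G)$ has an invariant plane, which gives an invariant pencil. ∎

## 2. Stability of minimal models

Call a polarization $L$ *critical* if it has an $L$-minimal model $Y_0$ with $K_{Y_0}+L_{Y_0}\equiv cF$. Here $0\le c\le1$, and $F$ is either $0$ or a general fibre of a contraction $Y_0\to\mathbb P^1$. Put $\alpha=a_{Y_0,L}\ge1$.

We use the following result.

**Theorem** (Birkar [Bi, Theorems 2.3 and 2.4]). *Fix $d,r,\epsilon$. Consider projective generalised $\epsilon$-lc pairs $(Y,B+M)$ of dimension $d$, with contractions $\pi:Y\to Z$, such that:*

- *$-K_Y$ is big over $Z$ and $K_Y+B+M\sim_{\mathbb R}\pi^*G$;*
- *$Z$ has a very ample divisor $A$ with $A^{\dim Z}\le r$ and $A-G$ ample.*

*If the non-zero coefficients of $B$ are bounded below, the pairs $(Y,B)$ are log bounded. Moreover, there is $t(d,r,\epsilon)>0$ such that $(Y,B+tP+M)$ is generalised klt whenever $P\ge0$ is $\mathbb R$-Cartier and $\pi^*A+B+M-P$ is pseudo-effective.*

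Below, $C$ denotes universal constants. Applying the first assertion with $B=F/2$, we see that $Y_0$ is bounded and has a very ample divisor $\Lambda$ with
$$\Lambda^3,\quad |K_{Y_0}\cdot\Lambda^2|,\quad F\cdot\Lambda^2,\quad L_{Y_0}\cdot\Lambda^2\ \le C.\tag{3}$$
Let $0\le\Delta\sim_{\mathbb R}L$ on a smooth model. The second assertion, with $B=0$ and $P=\Delta_{Y_0}$, gives
$$v(\Delta)+m_{Y_0}(L)(v)\le C\alpha(v)\quad\text{for all }v.\tag{4}$$

**Lemma 3.** *For $0<\tau<1$, the number of divisors $v$ exceptional over $Y_0$ with $\alpha(v)\le2-\tau$ is bounded in terms of $\tau$ alone.*

*Proof.* We use Demailly's approximation by multiplier ideals. Choose a resolution $V\to Y_0$ and a very ample $\Lambda_V$ in a bounded family. By (3), $d=L_V\cdot\Lambda_V^2$ is bounded. Generic projections $V\to\mathbb P^3$ show that $(Z\cdot\Lambda_V^2)\Lambda_V-Z$ is base-point-free for every prime divisor $Z$. So $d\Lambda_V-L_V$ is nef.

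Write $L=\sum c_iL_i$ with $L_i$ free, and let $\mathfrak b_i$ be the base ideal on $V$ of the system induced by $|L_i|$. For an integer $k>0$ let $J=\mathcal J(\prod\mathfrak b_i^{kc_i})$. The definition of $J$ and subadditivity [La, Chapter 9] give
$$m_V(L)(v)-A_V(v)/k\le v(J)/k\le m_V(L)(v).$$
By Nadel vanishing and Mumford regularity, $J\otimes\mathcal O(K_V+(\lceil kd\rceil+4)\Lambda_V)$ is globally generated. For fixed $k$, the pairs $(V,J)$ are therefore bounded, and they have log resolutions $U$ of bounded Picard number.

Put $\alpha'(v)=\alpha(v)+m_V(L)(v)-v(J)/k$. Then $\alpha\le\alpha'\le\alpha+A_V/k$. Also $\alpha'(v)=A_U(v)+v(R)$ for an $\mathbb R$-divisor $R$ on $U$. Since $\alpha'\ge1$, the divisor $R$ is effective. Hence $\alpha'(v)<2$ forces $v$ to lie on $U$.

Finally, $A_V\le A_{Y_0}\le C\alpha$ by (4). For $k>2C/\tau$, every $v$ with $\alpha(v)\le2-\tau$ thus lies on $U$. At most $\rho(U)$ of these are exceptional over $Y_0$. ∎

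**Proposition 4.** *For every $\eta>0$ there is $\delta>0$ with the following property. For each critical $L$ there are $s\in(1,1+\eta)$ and a model $Y$ such that:*

*(a) $Y$ is $tL$-minimal for all $t$ near $s$, and $Y\dashrightarrow Y_0$ is a birational contraction;*

*(b) every polarization $M$ that is $\delta$-close to $L$ has an $sM$-minimal model $K$-equivalent to $Y$.*

*Proof.* We may assume $\eta$ is smaller than any given universal constant. For $1\le t\le1+\eta$, (1) and (4) give
$$\alpha\ge\beta_{tL}\ge\alpha-(t-1)m_{Y_0}(L)\ge(1-C\eta)\alpha.\tag{5}$$

*Step 1: a long interval with a single minimal model.* Let $Y_1$ be a strict $(1+\eta)L$-minimal model. Divisors on $Y_0$ have $\alpha=1$, so they lie on $Y_1$. Moreover $A_{Y_1}\ge(1-C\eta)\alpha$.

By (T), a point of index $r\ge5$ on $Y_1$ gives $\lfloor r/2\rfloor$ exceptional divisors with $\alpha\le7/4$. By Lemma 3, $I_1K_{Y_1}$ is Cartier for a universal integer $I_1$. For small $\eta$, the inequality $A_{Y_1}(v)<2$ then implies $\alpha(v)\le2-1/(2I_1)$.

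Let $d(Y)$ be Shokurov's difficulty, the number of exceptional $v$ with $A_Y(v)<2$. Lemma 3 now bounds $2\rho(Y_1)+d(Y_1)$ by a universal constant. This quantity drops at every step of a $K$-MMP.

Run the $K$-MMP from $Y_1$ with scaling of $L$, letting the parameter $t$ decrease from $1+\eta$ to 1. No Mori fibration occurs for $t>1$, since $K+tL$ is big. Each model is $tL$-minimal between two consecutive thresholds, and the number of steps is bounded.

Hence some model $Y$ is $tL$-minimal on an interval $[s-2w,s+2w]\subset[1,1+\eta]$, where $w>0$ depends only on $\eta$. By (T) and the bound on $d(Y)$, the divisor $IK_Y$ is Cartier for a universal integer $I$.

The function $a_{Y,sL}$ is a convex combination of $A_Y$ and $a_{Y,(s+w)L}\ge1$. This gives
$$a_{Y,sL}(v)\ge1+w/(2I)\quad\text{for $v$ exceptional over }Y.\tag{6}$$
Together with (5), this proves (a). From $a_{Y,L}\le\alpha$ and (5) we also obtain
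$$m_Y(L)\le m_{Y_0}(L)\le C\alpha,\qquad A_Y\ge a_{Y,sL}\ge\alpha/2.$$

*Step 2: perturbing $L$.* From now on, implied constants depend only on $\eta$. On a smooth model, choose effective divisors
$$\Delta\sim_{\mathbb R}M-(1-2\delta)L,\qquad\Delta'\sim_{\mathbb R}(1+2\delta)L-M.$$
Their sum is equivalent to $4\delta L$. By (4) and the bound on $m_Y(L)$, both $v(\Delta)$ and $v(\Delta_Y)$ are $O(\delta)\alpha(v)$. Consequently
$$|m_Y(M)-m_Y(L)|=O(\delta)\alpha.\tag{7}$$
For $|t-s|\le w$ and small $\delta$, we also get
$$\beta_{tM}(v)\le\beta_{t(1-2\delta)L}(v)+t\,v(\Delta)\le a_{Y,tL}(v)+O(\delta)\alpha(v).\tag{8}$$

By (6) and (7), $a_{Y,sM}\ge1$ for small $\delta$. We may therefore run a $(K+sM)$-MMP from $Y$. It ends with an $sM$-minimal model, because $K+sM$ is big.

Let $Y'$ be any variety in this MMP, and consider the affine function $\varphi(t)=a_{Y',tM}-a_{Y,tL}$. Log discrepancies do not decrease along the MMP, so (7) gives $\varphi(s)\ge-O(\delta)\alpha$. By (1) and (8), $\varphi(s\pm w)\le O(\delta)\alpha$. Thus $|\varphi(0)|=O(\delta)\alpha$, that is,
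$$|A_{Y'}-A_Y|=O(\delta)A_Y.\tag{9}$$

*Step 3: every step of this MMP is a flop.* Suppose $Y'$ is $K$-equivalent to $Y$, and let $Y'\dashrightarrow Y''$ be the next step.

A divisorial step is $K$-negative because $M_{Y'}$ is movable, so in that case $Y''$ is terminal. After a small step, $Y''$ is terminal by (9), since exceptional divisors have $A_Y\ge1+1/I$.

Suppose $Y''$ has a point of index $r>\max(4,2I)$. By (T), some $v$ has $A_{Y''}(v)-1\in[1/(4I),3/(4I)]$. This contradicts (9), because $A_Y(v)\in\frac1I\mathbb Z$. So the index of $Y''$ is universally bounded. For small $\delta$, (9) now gives
$$A_{Y''}(v)=A_{Y'}(v)\quad\text{whenever either side is at most }2.$$

This excludes a divisorial step. It also excludes a $K$-flip in either direction, since the blow-up of a flipped curve has log discrepancy 2 on one side and less than 2 on the other. So the step is a flop, which proves (b). ∎

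## 3. A crepant model

**Proposition 5.** *For every $\eta>0$ there is $\delta>0$ with the following property. Let $f$ be primitive and $M$ a $\delta$-invariant polarization. Then there are $u>0$, $s\in(1,1+\eta)$ and an $suM$-minimal model $Y$ on which $f$ is crepant. Moreover, $Y$ has a birational contraction to a model $Y_0$ with a very ample divisor $\Lambda$ such that*
$$|K_{Y_0}\cdot\Lambda^2|\le C,\qquad(K_{Y_0}+uM_{Y_0})\cdot\Lambda^2\le\eta.$$

*Proof.* As in the Sarkisov program, we look for a wall between $M$ and $f^*M$. Fix a smooth model $W$ carrying both. For $\theta\in[0,1]$ put
$$L_\theta=u_\theta\big((1-\theta)M+\theta f^*M\big),$$
where $u_\theta>0$ is minimal such that $K_W+L_\theta$ is pseudo-effective. It depends continuously on $\theta$. The semiample divisor $K+L_\theta$ on a minimal model defines a fibration $\pi_\theta$ whose base has dimension at most 2.

Suppose all these bases are surfaces. Let $\gamma_\theta$ be the class on $W$ of a general fibre of $\pi_\theta$. This curve lies in the locus where $W$ and the minimal model are isomorphic. We have $(K_W+L_{\theta'})\cdot\gamma_\theta=0$ exactly when $\pi_{\theta'}=\pi_\theta$ as rational fibrations.

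There are countably many curve classes, so the loci on which $\pi_\theta$ is constant partition $[0,1]$ into countably many closed sets. By Sierpiński's theorem there is only one such set. Then $\pi_0=\pi_1=\pi_0\circ f$, contradicting primitivity.

Choose $\theta$ whose base is a point or $\mathbb P^1$, and put $L=L_\theta$, $u=u_\theta$, $\pi=\pi_\theta$. Then $L$ is $\delta$-invariant, and $K+L\equiv cF$ on its minimal model $Y_0$. If the base is a point, take $c=0$.

If the base is $\mathbb P^1$, then $-K_F\equiv L_{Y_0}|_F$ is nef and big, so $F$ is a weak del Pezzo surface. The system $|-2K_F|$ is free and big. A general member $\gamma$, in a general $F$, avoids any given subset of codimension two in $Y_0$. It satisfies $(K+L)\cdot\gamma=0$ and $L\cdot\gamma\le18$. By primitivity, $\pi\circ f$ is non-constant on $F$, hence on $\gamma$. Therefore
$$c\le(K+f^*L)\cdot\gamma\le\delta\,L\cdot\gamma\le18\delta.$$

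So $L$ is critical. Both $f^*L$ and $uM$ are $2\delta$-close to $L$. Let $Y$ and $s$ be given by Proposition 4. The transform of $Y$ by $f$ is $t f^*L$-minimal for $t$ near $s$. By part (b) and (2), it is $K$-equivalent to $Y$. Thus $f$ is crepant on $Y$.

Using (b) again, replace $Y$ by a $K$-equivalent $suM$-minimal model. The two inequalities follow from (3) and $c\le18\delta$. ∎

## 4. The anticanonical class is nef

Let $f$ be crepant on $Y$. In Sections 4 and 5, $f^*$ also denotes the strict transform on $N^1(Y)$. Let $\mathcal C$ be the convex cone generated by the classes $f^{i*}H$, with $i\in\mathbb Z$ and $H$ ample.

**Lemma 6.** *(a) On the normalised graph of the map between two $K$-equivalent models, the pull-back of $K$ is numerically trivial on every exceptional divisor. In particular, curves of indeterminacy are $K$-trivial.*

*(b) Every $G\in\mathcal C$ becomes nef after finitely many $G$-negative flops.*

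*Proof.* (a) Let $p,q$ be the projections. An exceptional divisor $E$ is contracted by both, so it is finite onto a product of curves $p(E)\times q(E)$. The class $p^*K=q^*K$ is trivial on the fibres of both projections, hence on $E$. Every curve of indeterminacy is some $p(E)$.

(b) By (a), on any model $K$-equivalent to $Y$, the class $G$ is a positive combination of mobile systems whose finitely many base curves are $K$-trivial. If $G$ is not nef, one of these curves spans a $G$-negative extremal ray. Its flop is a flip for a klt pair $(Y,\epsilon\Delta)$ with $\Delta\sim_{\mathbb R}G$. Such flips exist and terminate. ∎

Now assume that $f$ is primitive and $\lambda_1(f)=1$. By Lemma 1 and Proposition 5, $f$ is crepant on some model. **Fix such a model $Y$ with minimal Picard number**, and an ample Cartier divisor $H$ on it.

The action on $N^1(Y)$ preserves a lattice and has spectral radius 1. By Kronecker's theorem, some iterate $g=f^k$ acts unipotently. Let $e$ be the degree of the polynomial $n\mapsto g^{n*}H$, and put $H'=\sum_{0\le i<k}f^{i*}H$.

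Then $g^{n*}H'$ also has degree $e$. Its leading coefficient is non-zero, rational and $f$-invariant, and lies in $\overline{\mathcal C}$. Let $D$ be a positive multiple of it that is integral. If $e=0$, then $D$ is big, contradicting Lemma 2. So $e\ge1$.

**Proposition 7.** *The class $-K_Y$ is a positive multiple of $D$, and it is nef.*

*Proof.* Take $\eta_n\to0$ and the corresponding $\delta_n$ of Proposition 5.

Let $L$ be a $(\delta_n/2)$-invariant polarization from Lemma 1. For $\epsilon>0$, the class $D+\epsilon L_Y$ lies in $\mathcal C$, so it is nef on a $K$-equivalent model $Y_n$. Take $\epsilon$ small and add a much smaller ample class of $Y_n$. We obtain classes $G_n\to D$ such that $G_n$ is ample on $Y_n$, $G_n\ge D$, and
$$(1-\delta_n)G_n\le f^*G_n\le(1+\delta_n)G_n\quad\text{in }N^1(Y).$$

Let $M_n$ be the polarization defined by $G_n$ on $Y_n$. Any polarization is at most the pull-back of its push-forward. Applying this on $Y_n$ and on its transform by $f$ shows that $M_n$ is $\delta_n$-invariant.

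Proposition 5 gives $u_n$, $s_n$ and an $s_nu_nM_n$-minimal model $Y_n'$ on which $f$ is crepant. By (1), $\beta_{s_nu_nM_n}\ge A_{Y_n}=A_Y$, so every divisor on $Y_n'$ lies on $Y$. By minimality of $\rho(Y)$, the map $Y\dashrightarrow Y_n'$ is small. Hence $K_Y+s_nu_nG_n$ lies in the closed movable cone $\overline{\mathrm{Mov}}(Y)$.

Let $\phi_n:Y\dashrightarrow Y_{0,n}$ and $\Lambda_n$ be the contraction and the very ample divisor from Proposition 5. Put $\gamma_n(G)=\phi_{n*}G\cdot\Lambda_n^2$. This functional is integer-valued on Weil divisors and non-negative on pseudo-effective classes.

It is positive on non-zero $G\in\overline{\mathrm{Mov}}(Y)$. Indeed, $\gamma_n(G)=0$ gives $\phi_{n*}G=0$, while $G\le\phi_n^*\phi_{n*}G$ by the negativity lemma. So $G=0$.

We have $\gamma_n(D)\ge1$ and $u_n\gamma_n(D)\le u_n\gamma_n(G_n)\le C+\eta_n$. After passing to a subsequence, $u_n\to u$, and $K_Y+uD\in\overline{\mathrm{Mov}}(Y)$. Since $K_Y$ is not pseudo-effective, $u>0$. So the integers $\gamma_n(D)$ and $\gamma_n(K_Y)$ are bounded. Also
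$$0\le\gamma_n(K_Y+uD)\le\eta_n+|u-u_n|\gamma_n(D)\longrightarrow0.$$
The middle term takes finitely many values, so it is eventually zero. Therefore $K_Y+uD\equiv0$.

Finally, suppose $K_Y\cdot\Gamma>0$ for a curve $\Gamma$. By Lemma 6(a), $\Gamma$ is not a curve of indeterminacy of any $f^j$. So every class in $\mathcal C$ is non-negative on $\Gamma$. Hence $D\cdot\Gamma\ge0$, a contradiction. ∎

## 5. Proof of Theorem A

If $X$ is uniruled but not rationally connected, its maximal rationally connected fibration is invariant. So we keep the setting of Section 4 and seek a contradiction.

Rescale so that $D=-K_Y$. By Lemma 2, $h^0(mD)\le1$ for all $m$. In particular $D^3=0$.

For smooth $Y$ this already contradicts [BP]. For terminal $Y$, the number $c_1c_2$ can vanish [IJL], and more is needed. We treat the cases $D^2\cdot H>0$ and $D^2\cdot H=0$ separately.

### 5.1. Flops and the second Chern class

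The number $c_2(Y)\cdot G$ is computed on any resolution that is an isomorphism over the smooth locus.

**Lemma 8.** *Let $Y\to Z\leftarrow Y^+$ be a flop of terminal threefolds. Let $G$ be ample over $Z$, with transform $G^+$ anti-ample over $Z$. Then $c_2(Y^+)\cdot G^+>c_2(Y)\cdot G$.*

*Proof.* Adding a pull-back from $Z$ changes both sides equally, so we may assume that $G$ is ample.

We first reduce to the Gorenstein case. Choose $r$ with $rK_Z$ Cartier, a sufficiently ample $A$ on $Z$, and a general $\Delta\in|r(K_Z+A)|$. The associated cyclic covers of $Y$ and $Y^+$ are Gorenstein and terminal, since away from $\Delta$ they are locally unions of index-one covers.

Their second Chern classes are the pull-backs of $c_2+x\Delta^2+yK\cdot\Delta$, where $x,y$ depend only on $r$. As $\Delta$ misses the flopping locus, passing to the covers multiplies the difference in question by $r$. So we may assume that both threefolds have isolated hypersurface singularities.

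Let $S$ be a general member of a very ample multiple of $G$, with transform $S^+$. Resolve $S\dashrightarrow Y^+$ by point blow-ups $\sigma:S'\to S$, obtaining $h:S'\to Y^+$. Put $\mathcal E=\Omega_Y|_S$ and $\mathcal G=h^*\Omega_{Y^+}$.

The conormal sequence gives a two-term locally free resolution of $\Omega_{Y^+}$, which remains exact on $S'$. Thus $c_2(\mathcal G)=c_2(Y^+)\cdot S^+$. By $K$-equivalence, $c_1(\mathcal G)=\sigma^*c_1(\mathcal E)$. Riemann–Roch gives
$$c_2(Y^+)\cdot S^+-c_2(Y)\cdot S=\chi(\mathcal E)-\chi(\mathcal G)=\chi(\mathcal E)-\chi(\sigma_*\mathcal G)+\operatorname{length}R^1\sigma_*\mathcal G.$$

Over a singular point of $Y^+$, the sheaf $\mathcal G$ is the cokernel of a map $\mathcal O\to\mathcal O^4$. Its torsion there is $\mathcal O_E(E)$, where $E$ is the divisorial zero locus of that map. The divisor $E$ is $\sigma$-exceptional, so $H^0(\mathcal O_E(E))=0$. Hence $\sigma_*\mathcal G$ is torsion-free. It agrees with $\mathcal E$ outside a finite set, so $\chi(\sigma_*\mathcal G)\le\chi(\mathcal E)$.

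The surface $S^+$ is negative on the flopped curves, so it contains them. Some $\sigma$-exceptional curve $\Gamma\cong\mathbb P^1$ is therefore not contracted by $h$. The image of $\mathcal G\to\Omega_\Gamma$ is $\mathcal O(-j)$ with $j\ge2$. Since $R^1\sigma_*$ is right exact, $R^1\sigma_*\mathcal G\ne0$. ∎

### 5.2. The case $D^2\cdot H>0$

For $m>0$ with $mD$ Cartier, Kawamata–Viehweg vanishing in numerical dimension two gives $H^2(mD)=0$. As in Miyaoka's non-vanishing argument,
$$1\ge h^0(mD)\ge\chi(mD)=1+\tfrac m{12}\,c_2(Y)\cdot D.$$
So $c_2(Y)\cdot D\le0$.

By Lemma 6(a), the form $Q(G,G')=D\cdot G\cdot G'$ is $f$-invariant. By the Hodge index theorem it has exactly one positive direction. A unipotent Lorentzian isometry has Jordan blocks of size at most 3, so $Q(g^{n*}H',H)=O(n^2)$. The coefficient of $n^e$ in this polynomial is a positive multiple of $D^2\cdot H$. Hence $e\le2$.

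For $j\in\mathbb Z$, Lemma 6(b) makes $f^{j*}H$ nef on a model $Y^+$. The induced map $f^j:Y^+\dashrightarrow Y$ is then a small morphism, hence an isomorphism since $Y$ is $\mathbb Q$-factorial. Applying Lemma 8 to the inverse of each flop gives
$$c_2(Y)\cdot f^{j*}H\ge c_2(Y)\cdot H,$$
with equality only if $f^j$ is an automorphism of $Y$.

The polynomials $P_i(n)=c_2(Y)\cdot g^{n*}f^{i*}H$, for $0\le i<k$, are therefore bounded below on $\mathbb Z$. Their sum has degree at most 2, and its coefficient of $n^2$ is non-positive. So the sum is constant, and hence each $P_i$ is constant. From $P_0(1)=P_0(0)$ we conclude that $g$ is an automorphism.

It follows that
$$(g^{n*}H')^2\cdot H=H'^2\cdot(g^{-n})^*H=O(n^e).$$
But the coefficient of $n^{2e}$ on the left is a positive multiple of $D^2\cdot H$, and $e\ge1$. This is a contradiction.

### 5.3. The case $D^2\cdot H=0$

By [LMPTX, Theorem A], a nef anticanonical class on a $\mathbb Q$-factorial log canonical threefold is numerically effective. So there is a rational $m$-canonical form $\Phi$ with divisor $-mB$, where $B\ge0$ and $B\ne0$. Since $h^0(mD)=1$, the map $f$ preserves $\Phi$ up to a scalar.

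*Step 1: the canonical cover.* Let $\mathbb K$ be the cyclic extension of $\mathbb C(X)$ on which $\Omega=\Phi^{1/m}$ is a rational 3-form. The map $f$ extends to an automorphism of $\mathbb K$.

Over $Y\setminus B$, the normalisation of $Y$ in $\mathbb K$ is étale in codimension one, hence terminal. Take a log resolution of it near the preimage of $B$ and a small $\mathbb Q$-factorialisation elsewhere. Call the result $W$.

Let $F$ be the pull-back of a Cartier multiple of $B$, and let $S=F_{\rm red}$. Then $(W,S)$ is dlt, and $K_W=\operatorname{div}\Omega$ is supported on $S$. The divisor $F$ is nef of numerical dimension one, and its Iitaka dimension is $\kappa(F)=0$.

Choose $t>6$ such that $K_W+S+tF$ is effective, and run the MMP for this divisor. By the bound on lengths of extremal rays, each step is an $F$-trivial step of a $(K_W+S)$-MMP. So the properties of $(W,S)$ and $F$ just listed persist, and we may assume that $K_W+S+tF$ is nef.

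Let $A$ be ample on $W$. Since $F^2\cdot A=0$, we have $F\cdot S_i\cdot A=0$ for every component $S_i$ of $S$. Hence $(K_W+S+tF)\cdot F\cdot A=0$. The Hodge index theorem gives $K_W+S\equiv-cF$ for some $c\in\mathbb Q$.

If $c<0$, log abundance gives $\kappa(K_W+S)=1$. This contradicts $\kappa(F)=0$, as $K_W+S$ is supported on $S$. So $c\ge0$, and $K_W$ is not pseudo-effective.

*Step 2: the Albanese map.* Suppose $H^1(\mathcal O_W)\ne0$. Since $K_W$ is not pseudo-effective, the Albanese image has dimension 1 or 2. Its function field is preserved by every $\mathbb C$-automorphism of $\mathbb K$. Taking Galois invariants gives an $f$-invariant fibration of $X$, which is excluded.

So $H^1(\mathcal O_W)=0$. Then $K_W+S+cF\sim_{\mathbb Q}0$. This divisor is supported on $S$ and $\kappa(F)=0$, so it is zero. Thus $T=S+cF=-K_W$ is an effective integral divisor.

The sequence $0\to\omega_W\to\mathcal O_W\to\mathcal O_T\to0$ and the duality $H^2(\omega_W)\cong H^1(\mathcal O_W)^\vee$ give $H^1(\mathcal O_T)=0$. The numerically trivial bundle $\mathcal O_T(F)$ is therefore torsion. Replace $F$ by a multiple, and rescale $c$, so that this bundle is trivial.

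*Step 3: a local cover.* Let $N$ be a common multiple of the coefficients of $F$. On an analytic neighbourhood $V$ retracting onto $S$, the exponential sequence provides an $N$-th root of $\mathcal O(F)$ that is trivial on $S$.

Let $\pi:\tilde V\to V$ be the associated normalised cyclic cover. Then $\pi^*F=N\Sigma$, where $\Sigma$ is reduced and Cartier and $\mathcal O_\Sigma(\Sigma)$ is trivial.

Since $K_{\tilde V}+\Sigma=\pi^*(K_W+S)$, the pair $(\tilde V,\Sigma)$ is log canonical and $\tilde V$ is klt. Thus $\tilde V$ is Cohen–Macaulay and $\Sigma$ is Du Bois [KK]. Moreover $\omega_{\tilde V}\cong\mathcal O(-b\Sigma)$ with $b=1+cN$. Comparing orders of vanishing shows that $\pi$ maps the scheme $b\Sigma$ into $T$.

*Step 4: the bundle $\mathcal N_n=\mathcal O(\Sigma)|_{n\Sigma}$ is trivial for all $n$.* We follow Kawamata's infinitesimal argument [Ka]. That argument gives nothing at order $b$, and there we use Step 2 instead. We may treat each connected component of $\Sigma$ separately.

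The case $n=1$ is known. Assume $\mathcal N_n$ is trivial. Then the ideal of $\Sigma$ in $(n+1)\Sigma$ has a global generator $z$. For $j\le n+1$ we get exact sequences
$$0\to\mathcal O_{(j-1)\Sigma}\xrightarrow{z}\mathcal O_{j\Sigma}\to\mathcal O_\Sigma\to0.$$
The Du Bois surjection $H^i(\Sigma,\mathbb C)\to H^i(\mathcal O_\Sigma)$ factors through $H^i(\mathcal O_{j\Sigma})$, so all connecting maps vanish. As $\omega_\Sigma$ is trivial, we obtain $h^0(\mathcal O_{j\Sigma})=h^2(\mathcal O_{j\Sigma})=j$.

By duality, $h^0(\omega_{j\Sigma})=j$. Hence
$$0\to\omega_{n\Sigma}\to\omega_{(n+1)\Sigma}\to\mathcal O_\Sigma\to0$$
is exact on global sections. It follows that $\omega_{(n+1)\Sigma}=\mathcal N_{n+1}^{\,n+1-b}$ is trivial.

So $\mathcal N_{n+1}$ is torsion if $n+1\ne b$. If $n+1=b$, it is torsion because $\mathcal O_T(F)$ is trivial.

Global units on $n\Sigma$ lift to $(n+1)\Sigma$. The kernel of $\operatorname{Pic}((n+1)\Sigma)\to\operatorname{Pic}(n\Sigma)$ is therefore the torsion-free group $H^1(\mathcal O_\Sigma)$. Hence $\mathcal N_{n+1}$ is trivial.

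*Conclusion.* By Step 4, $\pi^*\mathcal O(F)$ is trivial on $\pi^{-1}(NF)$. The product of the $N$ Galois conjugates of a trivialisation trivialises $\mathcal O_{NF}(NF)$. Since $H^1(\mathcal O_W)=0$, this section lifts to $W$. So $h^0(NF)\ge2$, contradicting $\kappa(F)=0$.

This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Let $X$ be any projective threefold and assume $\lambda_1(f)=1$.

**Lemma 9.** *Let $\pi:X\to B$ be an $f$-invariant fibration of smooth projective varieties, with $\dim B\in\{1,2\}$. Suppose $f$ induces an automorphism of the generic fibre as a scheme. Then $\deg f^n$ is polynomially bounded.*

*Proof.* Let $h$ be the induced map on $B$, and let $A$ be ample on $B$. Then $\deg h^n=O(n^2)$ by [DF].

In the union of the spaces $N^1(W)$ over all smooth models $W$, let $\mathcal V$ be the span of the prime divisors that do not dominate $B$. By hypothesis, $f^*$ acts on the finite-dimensional space $(N^1(X)+\mathcal V)/\mathcal V$ and preserves the lattice of integral classes. Its $n$-th power has norm $O(\deg f^n)$.

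By Kronecker's theorem, $(f^{k*}-1)^mH\in\mathcal V$ for some $k,m\ge1$. Thus
$$-c\,\pi^*A\le(f^{k*}-1)^mH\le c\,\pi^*A$$
for some $c>0$. Apply $f^{kn*}$ and intersect with $H^2$. Siu's inequality on $B$ gives $h^{kn*}A\le O(n^2)A$. So the $m$-th finite difference of $n\mapsto\deg f^{kn}$ is $O(n^2)$, and $\deg f^{kn}=O(n^{m+2})$.

For $0\le j<k$, the class $f^{j*}H$ is at most a fixed multiple of $H$. The same bound therefore holds for all iterates. ∎

If $X$ is not uniruled, $f$ is a pseudo-automorphism of a $\mathbb Q$-factorial terminal minimal model. Kronecker's theorem on $N^1$ then gives Theorem B.

If $X$ is uniruled, Theorem A gives an invariant fibration $X\dashrightarrow B$, which we may take to have connected fibres. If $B$ is a surface, the generic fibre is a smooth curve and Lemma 9 applies.

Suppose $B$ is a curve. Let $S$ be the generic fibre over $\Bbbk=\mathbb C(B)$. Then $f$ extends to a semilinear birational self-map of $\bar S=S_{\bar\Bbbk}$. It suffices to find one of the following:

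- an invariant fibration of $S$ over a curve, which gives an invariant fibration of $X$ over a surface;
- a smooth projective model of $S$ on which $f$ is an automorphism, which we spread out in order to apply Lemma 9.

If $\bar S$ is not ruled, use its unique minimal model. If $\bar S$ is ruled and irrational, use its unique ruling.

Finally, let $\bar S$ be rational, and identify $\bar\Bbbk$ with $\mathbb C$ as an abstract field. Restrict to $\bar S$ a $\delta$-invariant polarization from Lemma 1, with $\delta$ small. Form $L_\theta$ and $\pi_\theta$ on $\bar S$ as in the proof of Proposition 5.

If all the bases are curves, the same argument shows that $\pi_0$ is invariant. It is defined over $\Bbbk$ because $L_0$ is, and we are done.

Otherwise some $\delta$-invariant $L=L_\theta$ satisfies $K+L\equiv0$ on its minimal model. Then
$$\tilde L=\mathrm{pr}_1^*L+\mathrm{pr}_2^*\mathcal O(2)$$
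is a critical polarization of $\bar S\times\mathbb P^1$, and $(f\times\mathrm{id})^*\tilde L$ is $\delta$-close to it.

Let $Y$ and $s$ be given by Proposition 4. Semilinear isomorphisms transport log discrepancies and minimal models. So part (b) and (2) show, as before, that $f\times\mathrm{id}$ preserves $A_Y$.

Let $S'$ be the strict $sL$-minimal model of $\bar S$. It is a smooth surface whose curves are exactly the $v$ with $\beta_{sL}(v)=1$. It is therefore unique and descends to $\Bbbk$.

The product $S'\times\mathbb P^1$ is $s\tilde L$-minimal, so it is $K$-equivalent to $Y$ by (2). Hence $f$ permutes the curves of $S'$, and so it is an automorphism of $S'$. This proves Theorem B. ∎
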